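# The Isoperimetric Problem for Minkowski Valuations in High Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Euclidean balls are shown to be the only minimizers of $V_{i+1}(\Phi K)/V_{i+1}(K)^i$ for every non-trivial continuous, translation invariant and $\mathrm{SO}(n)$ equivariant Minkowski valuation $\Phi$ of degree $i$, provided that $\varepsilon n\le i\le(1-\varepsilon)n$ and $n\ge n_0(\varepsilon)$. No monotonicity, parity or regularity is assumed. This solves a problem of Alesker, Bernig and Schuster for all but a vanishing proportion of the degrees as the dimension grows.

## 1. Introduction and statement of main results

Let $\mathcal K^n$ be the space of convex bodies (non-empty compact convex sets) in $\mathbb R^n$, $n\ge3$, and let $B$ be the Euclidean unit ball. A *Minkowski valuation* is a map $\Phi:\mathcal K^n\to\mathcal K^n$ such that
$$\Phi K+\Phi L=\Phi(K\cup L)+\Phi(K\cap L)$$
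whenever $K\cup L$ is convex. We write $\mathbf{MVal}_i$ for the cone of continuous, translation invariant and $\mathrm{SO}(n)$ equivariant Minkowski valuations of degree $i$. For $1\le i\le n-1$ this cone is infinite dimensional. It contains the projection body operator $\Pi_i$ and a mean section operator of Goodey and Weil.

Alesker, Bernig and Schuster [1] used their decomposition of the space of valuations to prove a Brunn–Minkowski inequality and an upper bound for the intrinsic volume $V_{i+1}(\Phi K)$, $\Phi\in\mathbf{MVal}_i$. They singled out its lower estimate in terms of $V_{i+1}(K)$ as the major open problem about this functional. For $\Pi_{n-1}$ the expected answer is Petty's conjecture, and for $\Pi_i$ it is a conjecture of Lutwak [12], who showed that it follows from Petty's. Petty's conjecture was recently proved by Chen, Feng, Li, Xi and Xu [6] for $n=3$ and by OpenAI [14] for $n\ge4$.

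For general valuations, Ortega-Moreno and Schuster [15] related the problem to the fixed points of $\Phi^2$. They, and later Brauner and Ortega-Moreno [4], proved uniqueness of fixed points *near the ball* under additional hypotheses on $\Phi$. The method of [14] uses the convexity of the kernel $|u\cdot v|$, whereas the kernel of a general valuation may be non-convex and unbounded from below. Moreover, no description of $\mathbf{MVal}_i$ is known for $i\le n-2$. Its weakly monotone members were classified in [5], where it is also shown that there are others.

Our main result is global and applies to the whole cone.

**Theorem 1.** *For every $\varepsilon>0$ there is an $n_0$ with the following property. Let $n\ge n_0$ and $\varepsilon n\le i\le(1-\varepsilon)n$, and let $\Phi\in\mathbf{MVal}_i$ be non-trivial. If $K\in\mathcal K^n$ has non-empty interior, then*
$$\frac{V_{i+1}(\Phi K)}{V_{i+1}(K)^i}\ \ge\ \frac{V_{i+1}(\Phi B)}{V_{i+1}(B)^i},$$
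*with equality if and only if $K$ is a ball.*

Thus the problem is solved for $n-o(n)$ of the $n-1$ degrees. We do not treat small dimensions or degrees outside the stated range, and we do not compute $n_0$.

Put $v_j=V_j/V_j(B)$. For $\dim K\ge i+1$, define the *isoperimetric deficit* and the *Urysohn deficit* by
$$I(K)=\log\frac{v_i(K)}{v_{i+1}(K)^{i/(i+1)}},\qquad U(K)=\log\frac{v_1(K)}{v_{i+1}(K)^{1/(i+1)}}.$$
The inequality of Theorem 1 says that $U(\Phi K)\le I(K)$. We deduce it from a reverse Urysohn inequality. (See [16] for reverse inequalities for general bodies.)

**Theorem 2.** *Let $n,i,\Phi$ be as in Theorem 1. There is a $c_0=c_0(\varepsilon)>0$ such that*
$$U(\Phi K)\le(1-c_0)\,I(K)$$
*whenever $K$ and $\Phi K$ have dimension at least $i+1$ and $I(\Phi K)\le2I(K)$.*

The proof has three main steps. First, convexity of the values of $\Phi$ alone gives bounds on its kernel which are uniform in $n$ (Section 4). Second, log-concavity reduces the estimate of $V_{i+1}(\Phi K)$ to that of the volume of a parallel body (Section 5). Third, under suitable anisotropic Gaussian measures the gradient of the support function of $\Phi K$ is almost affine, so this volume can be compared with a determinant (Sections 6 and 7). As in [14], a choice of position takes care of the harmonics of degree two. The passage to Theorem 1 uses the class reduction technique of Schneider and Lutwak, in the form given in [1].

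## 2. Convex bodies and Minkowski valuations

Our general reference is [18]. Throughout,
$$m=i+1,\qquad k=n-i,\qquad \alpha=i/n,\qquad \beta=k/n .$$
We write $\xi$ for a uniform random unit vector. Norms of functions on $S^{n-1}$ refer to its law, and $\pi_l$ is the projection onto spherical harmonics of degree $l$.

For symmetric matrices we put $\langle X\rangle=\frac1n\operatorname{tr}X$ and $|X|^2=\langle X^2\rangle$, and $\|X\|$ is the operator norm. Scalars are identified with multiples of the identity. If $\Sigma>0$ and $\langle\Sigma\rangle=1$, let $J(\Sigma)=-\langle\log\Sigma\rangle\ge0$. We often use that $\operatorname{Var}(\xi\cdot X\xi)\le2|X-t|^2/n$ for all $t\in\mathbb R$.

Let $h_K$ be the support function of $K$, and let $s_j(K)$ be its $j$th area measure, normalized to have mass $v_j(K)$. Then $\int h_K\,ds_j(K)=v_{j+1}(K)$. The sequence $v_j(K)$ is log-concave and $v_0=1$. Hence $I,U\ge0$. If one of them vanishes, then $v_2=v_1^2$, so $K$ is a ball. Minkowski's inequality states that
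$$\int h_N\,ds_i(K)\ge v_m(K)^{i/m}v_m(N)^{1/m}.\tag{2.1}$$
For bodies of dimension at least $m$, equality implies that they are homothetic [18, Section 7.6]. Let $\kappa_m$ be the volume of the $m$-dimensional unit ball. Since $V_m(B)\le2^n\kappa_m$, every $m$-dimensional subspace $F$ satisfies
$$v_m(N)\ge2^{-n}\operatorname{vol}_m(N|F)/\kappa_m .\tag{2.2}$$
If $\|\cdot\|_P$ is the gauge of a body $P$ with $0$ in its interior and $D>0$, then
$$v_n(P)^{1/n}=(\det D\cdot\mathbb E\|D\xi\|_P^{-n})^{1/n}\ge(\det D)^{1/n}\exp(-\mathbb E\log\|D\xi\|_P).\tag{2.3}$$

We normalize non-trivial $\Phi\in\mathbf{MVal}_i$ by $\Phi B=B$. By [19, 7], there is an integrable zonal *generating function* $f$ such that, in the sense of distributions,
$$h_{\Phi K}(u)=\int f(u\cdot v)\,ds_i(K,v).\tag{2.4}$$
Adding a linear function to $f$ does not change (2.4). If $P_l$ is the Legendre polynomial of dimension $n$ and $a_l=\mathbb Ef(\xi_1)P_l(\xi_1)$, then $\pi_lh_{\Phi K}=a_l\pi_ls_i(K)$. In particular, $v_1(\Phi K)=v_i(K)$, and $\Phi K$ contains its Steiner point $0$. By [1, Corollary 7.2],
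$$\int h_{\Phi K}\,ds_i(L)=\int h_{\Phi L}\,ds_i(K).\tag{2.5}$$
Convolution with a zonal probability density preserves support functions [11]. So every $\Phi$ is a pointwise limit of normalized valuations with smooth generating functions.

Let
$$G_\Phi(K)=U(\Phi K)-I(K)=\tfrac1m\log\big(v_m(K)^i/v_m(\Phi K)\big).$$
By (2.5) and (2.1),
$$v_m(\Phi K)=\int h_{\Phi^2K}\,ds_i(K)\ge v_m(K)^{i/m}v_m(\Phi^2K)^{1/m}.$$
This is the class reduction inequality
$$G_\Phi(\Phi K)\ge G_\Phi(K),\tag{2.6}$$
in which equality implies that $K$ and $\Phi^2K$ are homothetic. For $0<\eta<1$, put $\Phi_\eta K=(1-\eta)\Phi K+\eta v_i(K)B$. This body contains $\eta v_1(\Phi_\eta K)B$, so
$$I(\Phi_\eta K)\le i\log(1/\eta).\tag{2.7}$$

## 3. Mean section operators

This section holds for all $n$ and $1\le i\le n-1$. Put $d_l=(l-1)(l+n-1)/(n-1)$ and $\mu_l=\mu_l^{(i)}=\varrho_l\varrho_l'$, where
$$\varrho_l=\frac{\Gamma(\frac{l+1}2)\Gamma(\frac i2)}{\Gamma(\frac12)\Gamma(\frac{l+i}2)},\qquad \varrho'_l=\frac{\Gamma(\frac{l+k}2)\Gamma(\frac{n-1}2)}{\Gamma(\frac k2)\Gamma(\frac{l+n-1}2)} .$$
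Goodey and Weil [9] proved that Berg's function of dimension $k+1$ generates a member $\mathrm M$ of $\mathbf{MVal}_i$, the mean section operator. Its multipliers were computed in [2]. In our normalization they are $-\mu_l/d_l$ for $l\ge2$. By Abel summation,
$$\int h_{\mathrm MK}\,ds_i(K)=v_i(K)^2-\mathcal E_i(K),\qquad \mathcal E_i(K):=\sum_{l\ge2}\frac{\mu_l}{d_l}\|\pi_ls_i(K)\|_2^2 .$$

**Theorem 3.1.** *If $\dim K\ge m$, then $\mathcal E_i(K)\le v_i(K)^2-v_m(K)^{2i/m}\le2v_i(K)^2I(K)$.*

*Proof.* The second inequality is $1-e^{-2I}\le2I$. We prove the first by induction on $i$. For $i=1$ we have $\mu_l=1$ and $\pi_ls_1(K)=-d_l\pi_lh_K$, so equality holds.

Let $i\ge2$ and $t=1-1/i$. Since $\Gamma(x)/\Gamma(x+\frac12)$ decreases, so does $\mu^{(i)}_l/\mu^{(i-1)}_l$ as a function of $l$. For $l\ge2$ this ratio is therefore at most its value $tk/(k+1)\le t$ at $l=2$.

Assume that $v_i(K)=1$, and put $N=\mathrm M_\eta K$ and $e=(1-\eta)\mathcal E_i(K)$. By (2.1), $1-e\ge\exp(-I(K)-U(N))$. Moreover,
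$$\sum_{l\ge2}\frac{d_l}{\mu_l^{(i-1)}}\|\pi_lh_N\|_2^2\le te .$$
Write $x=v_{i-1}(N)$ and $y=v_i(N)^t$. The Cauchy–Schwarz inequality and the induction hypothesis give
$$v_i(N)=\int h_N\,ds_{i-1}(N)\ge x-\sqrt{te}\,\sqrt{x^2-y^2}\ge\sqrt{1-te}\;y\ge(1-e)^{t/2}y .$$
Since $\frac1i\log v_i(N)=I(N)/i-U(N)$, it follows that $U(N)-I(N)/i\le\frac t2(I(K)+U(N))$. Equivalently,
$$(1-t/2)\,G_{\mathrm M_\eta}(K)\le\big(I(\mathrm M_\eta K)-I(K)\big)/i .$$
If $G_{\mathrm M_\eta}(K)>0$, then by (2.6) the deficit $I$ would tend to infinity along the orbit of $K$, contrary to (2.7). Hence $U(N)\le I(K)$ and $1-e\ge\exp(-2I(K))$. Let $\eta\to0$. ∎

**Corollary 3.2.** *Let $\dim K\ge m$, $v_i(K)=1$, $S=n\int v\otimes v\,ds_i(K,v)$ and $\gamma=(n+1)a_2$. Then*
$$\pi_2h_{\Phi K}(u)=\frac{n+2}{2(n+1)}\,\gamma\,u\cdot(S-1)u,\qquad 1+\gamma(S-1)\ge0,\qquad-\frac\beta\alpha\le\gamma\le1 .$$
*Moreover, $\langle S\rangle=1$, $0\le S\le1/\beta$ and $|S-1|^2\le4(\alpha/\beta)I(K)$.*

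*Proof.* We have $\pi_2s_i(K)(u)=\frac{n+2}2u\cdot(S-1)u$. This gives the first formula and, by Theorem 3.1, the last. It also gives
$$1+\gamma(S-1)=n\,\mathbb E\,\nabla h_{\Phi K}(\xi)\otimes\xi .$$
The right side is a positive multiple of the mean Hessian of $h_{\Phi K}$, hence positive semidefinite. This argument applies whenever $v_i(K)=1$. For an $i$-dimensional ball, $S$ has the eigenvalues $0$ and $1/\beta$, which yields the range of $\gamma$. For $\Phi=\mathrm M$ we have $\gamma=-\beta/\alpha$, which yields $S\le1/\beta$. ∎

## 4. Generating functions

In Sections 4 to 7 we assume that $\varepsilon\le\alpha\le1-\varepsilon$, that $n$ is large, and that $f$ is smooth. Positive constants $c,C$ may depend on $\varepsilon$ and on a parameter $\delta$ introduced in Section 6. Constants $c_0,C_0$ depend on $\varepsilon$ only. All of them may change from line to line, and none depends on $n$, $\Phi$ or the bodies involved.

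For $\psi\in C[-1,1]$, put
$$\mathcal T\psi(t)=(1-t^2)^{\frac{k-1}2}\psi(t)+(k-1)\,t\int_0^t\psi(x)(1-x^2)^{\frac{k-3}2}dx .$$
Let $e$ be a unit vector. Brauner, Hofstätter and Ortega-Moreno [3, Corollary 3.11] showed that $\int\psi(e\cdot v)\,ds_i(K,v)$ is the integral of $\mathcal T\psi(e\cdot v)$ against a non-negative measure. This measure is a multiple of the mixed area measure of $K$ and the disk $B\cap e^\perp$. For the double cone over this disk whose lateral normals have heights $t$ and $-t'$, where $0<t,t'\le1$, the integral equals
$$\frac{\kappa_{n-1}}{n\kappa_n}\Big(\frac{\mathcal T\psi(t)}t+\frac{\mathcal T\psi(-t')}{t'}\Big).\tag{4.1}$$
See [3], or Firey's formula [8] for bodies of revolution.

**Lemma 4.1.** *If $v_i(K)=1$, then $\int(e\cdot v)^{2p}ds_i(K,v)\le(2p-1)!!\,(k-1)^{-p}$ for all $p\in\mathbb N$. Consequently, for $0\le t<1$,*
$$\int e^{t(k-1)(e\cdot v)^2/2}\,ds_i(K,v)\le(1-t)^{-1/2}.$$

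*Proof.* For $\psi(t)=t^{2p}-\frac{k-1}{2p+1}t^{2p+2}$, integration by parts gives
$$\mathcal T\psi(t)=t^{2p}(1-t^2)^{\frac{k-1}2}+(k-1)t\int_0^tx^{2p+2}(1-x^2)^{\frac{k-3}2}dx\ge0 .$$
Now use induction on $p$. ∎

**Proposition 4.2.** *We have $\Phi K\subseteq Cv_i(K)B$ for all $K$. After a linear function has been added to $f$,*
$$|f(t)|\le C(1+\sqrt n|t|)(1-t^2)^{-\frac{k-1}2},\qquad |a_l|\le Cl\varrho_l\quad(l\ge2).\tag{4.2}$$

*Proof.* Let $R$ be the least number with $\Phi K\subseteq Rv_i(K)B$ for all $K$. It is finite, because $0\in\Phi K$ and $v_1(\Phi K)=v_i(K)$. We first prove (4.2) with $CR$ in place of $C$.

Put $\phi=\mathcal Tf$. Since $\mathcal T$ fixes linear functions, we may assume that $\phi(1)=\phi(-1)$. The expression (4.1) for $f$ lies between $0$ and $R$ times the expression for $\psi=1$. Also $0\le\mathcal T1(t)\le1+C\sqrt n|t|$. Taking first $t=t'=1$, and then one of $t,t'$ equal to $1$, we get $|\phi(t)|\le CR(1+\sqrt n|t|)$. The inverse of $\mathcal T$ is given by
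$$f(t)=(1-t^2)^{-\frac{k-1}2}\phi(t)-(k-1)t\int_0^t\phi(x)(1-x^2)^{-\frac{k+1}2}dx .$$
For increasing $\psi$ and $t>0$ we have $t\int_0^t\psi\le2\int_0^tx\psi(x)\,dx$. The bound on $f$ follows.

Let $y$ be uniform on $S^i$. Comparing densities, we obtain
$$|a_l|\le CR\;\mathbb E\,(1+\sqrt n|y_1|)\,|P_l(y_1)|.\tag{4.3}$$
Laplace's formula gives $|P_l(t)|\le\mathbb E(t^2+(1-t^2)\omega^2)^{l/2}$, where $\omega$ is a coordinate of a uniform point of $S^{n-2}$. Replacing this sphere by $S^{i-1}$ increases $\omega^2$ stochastically. Hence $|a_l|\le CR(b_l+\sqrt n\,b_{l+1})$, where $b_l=\mathbb E(y_1^2+y_2^2)^{l/2}$. Here $b_l\le C\sqrt l\,\varrho_l$ and $b_{l+1}^2\le b_lb_{l+2}\le b_l^2(l+2)/i$. Thus $|a_l|\le CRl\varrho_l$.

It remains to bound $R$. Let $v_i(K)=1$. The number $\varrho_l$ is the $l$th absolute moment of a coordinate on $S^{i-1}$. By this and Lemma 4.1, both $\varrho_l$ and $|\int P_l(e\cdot v)\,ds_i(K,v)|$ are at most $(Cl/(n+l))^{l/2}$. The space of harmonics of degree $l$ has dimension at most $(C(n+l)/l)^l$. Therefore $|\pi_lh_{\Phi K}(e)|\le RC^l$. Jensen's inequality for the Poisson kernel at the point $te$ gives
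$$t\,h_{\Phi K}(e)\le\sum_lt^l\pi_lh_{\Phi K}(e)\le1+R\sum_{l\ge2}(Ct)^l .$$
For a small constant $t$ this yields $tR\le1+tR/2$, so $R\le C$. ∎

**Corollary 4.3.** *Let $\dim K\ge m$, $v_i(K)=1$ and $h_l=\pi_lh_{\Phi K}$. Then*
$$\|h_l\|_2^2\le(Cl/n)^{l/2}I(K),\qquad 2\le l\le n .$$
*For every sufficiently small $\delta_1>0$ there is a $c>0$ such that, for large $n$,*
$$\sum_{l>\delta_1n}(1+l(l+n-2))\|h_l\|_2^2\le e^{-cn}I(K).$$

*Proof.* By Theorem 3.1 and (4.2),
$$\|h_l\|_2^2\le2d_la_l^2\mu_l^{-1}I(K)\le Cl^4\chi_lI(K),\qquad\chi_l=\varrho_l/\varrho_l' .$$
Since $\varrho'_l$ is the moment of order $l/2$ of a beta variable with mean $k/(n-1)$, we have $\varrho'_l\ge\beta^{l/2}$. So $\chi_l\le(Cl/n)^{l/2}$, which proves the first claim. Moreover,
$$\frac{\chi_{l+2}}{\chi_l}=\frac{(l+1)(l+n-1)}{(l+i)(l+k)}\le1 .$$
This takes care of the range $\delta_1n<l\le n^p$, for any fixed $p$.

For $l>n^p$, put $z=n/l$. We have $\mathbb EP_l(\xi_1)^2\le z^{n-2}$, since the left side is the reciprocal of the dimension of the space of harmonics. Split (4.3) according to whether $1-y_1^2\le z^2$. Use $|P_l|\le1$ on this part and the Cauchy–Schwarz inequality on the other. This gives
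$$|a_l|\le n^Cz^{\min(i,n/2)-2}.$$
On the other hand, $\mu_l\ge l^{-i}$, because $\Gamma(x+a)/\Gamma(x)\le(x+a)^a$. Now $2\min(i,n/2)\ge(1+\varepsilon)i$. For large $p=p(\varepsilon)$ we obtain $a_l^2/\mu_l\le n^Cl^{4-\varepsilon i/2}$, and the remaining sum is at most $e^{-cn}I(K)$. ∎

For an $i$-dimensional subspace $F$, let $B_F$ be the ball in $F$ with $v_i(B_F)=1$. Then $s_i(B_F)$ is the uniform probability measure on $S^{n-1}\cap F^\perp$. We write $P_F$ for the orthogonal projection onto $F$.

**Lemma 4.4.** *There is a $\vartheta\in[0,1]$ such that, for all $F$ and $u$,*
$$h_{\Phi B_F}(u)\ge\Big(1-\frac C{\sqrt n}\Big)\Big(\vartheta\frac{|P_Fu|}{\sqrt\alpha}+(1-\vartheta)\frac{|P_{F^\perp}u|}{\sqrt\beta}\Big).$$

*Proof.* By (2.4), the left side is $\psi(|P_Fu|,|P_{F^\perp}u|)$, where $\psi$ is a planar support function which is even in each variable. It is $C$-Lipschitz by Proposition 4.2. Since $\mathbb Eh_{\Phi B_F}(\xi)=1$, we have $\psi(\sqrt\alpha,\sqrt\beta)\ge1-C/\sqrt n$. Take a supporting linear function of $\psi$ at this point. Its coefficients are non-negative. ∎

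## 5. Parallel bodies and ellipsoids

In this section $N$ is a body of dimension at least $m$, and $i/2\le j\le m$. We put
$$\alpha_j=\frac jn,\quad \beta_j=1-\alpha_j,\quad q=\frac{v_m(N)}{v_i(N)},\quad r=\frac{\beta_jq}{\alpha_j},\quad \mathcal V_j(N)=\frac1m\log v_m(N)+\frac{m-j}jI(N).$$

**Lemma 5.1.** *Let $\Sigma=A^2$ with $A>0$ and $\langle\Sigma\rangle=1$. Let $H>0$ and $\nu\ge\beta_j$ with $\nu\Sigma\le1$. Suppose that a symmetric matrix $W$ commutes with $A$ and satisfies*
$$\alpha_jW\ge HA^{-1}(1-\nu\Sigma),\qquad v_n(N+rB)^{1/n}\ge e^{-\eta}\det(W+rA)^{1/n}.$$
*Then*
$$\alpha_j\mathcal V_j(N)\ge\alpha_j\log H+\tfrac12J(\Sigma)-\eta-(\nu-\beta_j)\log(H/q)-\log(\nu/\beta_j).$$

*Proof.* Log-concavity gives $v_t(N)\le v_i(N)q^{t-i}$ for all $t$. By Steiner's formula, $v_n(N+rB)\le v_i(N)q^{-i}(r+q)^n$. Since $r+q=q/\alpha_j$ and $\log v_i(N)-(i-j)\log q=j\mathcal V_j(N)$, we get
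$$\alpha_j\mathcal V_j(N)+\eta\ge\alpha_j\log q+\langle\log(\alpha_jW/q+\beta_jA)\rangle .$$
Let $w,\sigma$ be corresponding eigenvalues of $W,\Sigma$. By the inequality of the arithmetic and geometric means,
$$\frac{\alpha_jw}q+\beta_j\sqrt\sigma\ge\frac{\beta_j}{\nu\sqrt\sigma}\Big((1-\nu\sigma)\frac Hq+\nu\sigma\Big)\ge\frac{\beta_j}{\nu\sqrt\sigma}\Big(\frac Hq\Big)^{1-\nu\sigma}.$$
Take logarithms and average. ∎

In the next lemma the error is the *mean square* of the deviation from an affine map. This is what allows us to treat arbitrarily small deficits.

**Lemma 5.2.** *Let $0\le X\le C$ and $c\le\lambda\le C$ be such that $\Sigma=A^2=(\beta_j+\alpha_jX/\lambda)^{-1}$ has $\langle\Sigma\rangle=1$, so that $\lambda=\langle X\Sigma\rangle$. Let $\Lambda^{-1}\le q\le\Lambda$ with $\Lambda\ge2$. Suppose that a measurable map $p:S^{n-1}\to N$ and a vector $b$ satisfy*
$$\mathbb E|p(\xi)-b-XA\xi/\sqrt\lambda|^2\le\eta,\qquad\mathbb E\,p(\xi)\cdot A\xi\ge\sqrt\lambda-\eta,\qquad|X-1|^2+|\Sigma-1|^2\le n\eta .$$
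*Then $\mathcal V_j(N)\ge\frac12\log\lambda+J(\Sigma)/(2\alpha_j)-\Lambda^C\eta$.*

*Proof.* We may take $b=\mathbb Ep\in N$ and translate so that $b=0$. Put
$$W=XA/\sqrt\lambda,\quad D=W+rA,\quad P=N+rB,\quad y=A\xi/|A\xi|,\quad e=D\xi-p-ry,\quad d=\langle AD\rangle\ge r .$$
By the hypotheses and the variance bound for quadratic forms, each of $\mathbb E(|A\xi|-1)^2$, $\mathbb E|e|^2$ and $\mathbb E(y\cdot D\xi-d)^2$ is at most $\Lambda^C\eta$. Also
$$y\cdot e=A\xi\cdot(W\xi-p)+(1-|A\xi|)\,y\cdot(W\xi-p)+r(|A\xi|-1).$$
Since $\mathbb E|A\xi|\le1$, this gives $\mathbb E\,y\cdot e\le\Lambda^C\eta$.

As $0,p\in N$, we have
$$\|z\|_P\le\max\{1,|z-p|/r\},\qquad z\in\mathbb R^n.\tag{5.1}$$
Suppose that $|e|\le d/2$, and let $t=1-y\cdot e/d$. Then $tD\xi-p=ry+e'$, where $|e'|\le\Lambda^C|e|$ and $y\cdot e'=(y\cdot e)(1-y\cdot D\xi/d)$. From (5.1) and $|ry+e'|\le r+y\cdot e'+|e'|^2/(2r)$ we obtain
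$$\log\|D\xi\|_P\le y\cdot e/d+\Lambda^C\big(|e|^2+(y\cdot D\xi-d)^2\big).$$
For $|e|>d/2$ the same estimate follows from $\|D\xi\|_P\le1+|e|/r$. Now apply (2.3), and Lemma 5.1 with $H=\sqrt\lambda$ and $\nu=\beta_j$. ∎

**Corollary 5.3.** *Let $c\le X\le C$, and choose $\lambda$ so that $\Sigma=(\beta_m+\alpha_mX/\lambda)^{-1}$ has $\langle\Sigma\rangle=1$. Then*
$$\tfrac1m\log v_m(X^{1/2}B)\ge\tfrac12\log\langle X\Sigma\rangle+J(\Sigma)/(2\alpha_m)-C|X-1|^2/n .$$

*Proof.* The trace of $\Sigma$ increases with $\lambda$. So $\lambda$ exists and lies between the extreme eigenvalues of $X$, and $|\lambda-1|+|\Sigma-1|\le C|X-1|$. For $N=X^{1/2}B$, the ratio $q$ lies between the extreme semi-axes. Apply Lemma 5.2 with $j=m$ and $p=XA\xi/|X^{1/2}A\xi|$. ∎

**Lemma 5.4.** *Let $0<\Sigma\le1/\beta$, $\Sigma'>0$ and $\langle\Sigma\rangle=\langle\Sigma'\rangle=1$. Put $\tau=\langle\Sigma\Sigma'\rangle$. Then*
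$$\alpha\log\frac{1-\beta\tau}\alpha\ge-\sqrt\beta\,J(\Sigma)-J(\Sigma').\tag{5.2}$$
*If also $\Sigma'\le1/\beta$ and $-\beta/\alpha\le\gamma\le1$, then*
$$\gamma(\tau-1)\ge-(1-c_0)\big(J(\Sigma)+J(\Sigma')\big)/\alpha .\tag{5.3}$$

*Proof.* For $\sigma>0$ we have
$$\sigma\log\sigma-\sigma+1\le\max\{1,\sqrt\sigma\}(\sigma-1-\log\sigma).$$
Indeed, for $\sigma\le1$ the difference of the two sides is $2(\sigma-1)-(\sigma+1)\log\sigma\ge0$. For $\sigma=y^2\ge1$ it is $(1+y)(y^2-1-2y\log y)\ge0$. Hence $\beta\langle\Sigma\log\Sigma\rangle\le\sqrt\beta J(\Sigma)$.

Put $x=(1-\beta\tau)/\alpha$ and $Y=\beta+(1-\beta\Sigma)/x$. Since $\langle Y\Sigma'\rangle=1$, we have $\langle\log Y\rangle\le J(\Sigma')$. On the other hand, $\beta+(1-\beta\sigma)/x\ge\sigma^{-\beta\sigma}x^{-(1-\beta\sigma)}$. Thus $\langle\log Y\rangle\ge-\sqrt\beta J(\Sigma)-\alpha\log x$, which proves (5.2).

For (5.3), it suffices to bound $\log(1+\gamma(\tau-1))$ at the two extreme values of $\gamma$. For $\gamma=-\beta/\alpha$, average (5.2) and its mirror image. For $\gamma=1$, use $\log\tau\ge-J(\Sigma)-J(\Sigma')$ and $\alpha\le1-\varepsilon$. ∎

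## 6. Gaussian estimates

In this section and the next, $K$ and $N=\Phi K$ have dimension at least $m$, and
$$v_i(K)=1,\qquad I(N)\le3I(K).$$
We write $s=s_i(K)$, $h=h_N$, $I=I(K)$, $U=U(N)$ and $T=\log n$. The matrix $S$ is that of Corollary 3.2.

Fix $0<\delta\le\varepsilon/4$, and use Section 5 with $j=\lfloor(1-\delta)i\rfloor$. Then
$$\beta_j\ge\beta+\delta\alpha,\qquad q=e^{-U-I(N)},\qquad U\le-\mathcal V_j(N)+6\delta I.\tag{6.1}$$
Let $g,g_1,g_2$ be independent centered Gaussian vectors with covariance $1/n$, and put $H(\Sigma)=\mathbb Eh(\Sigma^{1/2}g)$.

**Lemma 6.1.** *If $0<\Sigma\le1/\beta_j$, $\langle\Sigma\rangle=1$ and $J=J(\Sigma)$, then*
$$\log H(\Sigma)\ge\max\Big\{-I-\frac J{2(1-\delta)},\ -C_0J\Big\}-C .$$

*Proof.* Let $\sigma_1\ge\dots\ge\sigma_n$ be the eigenvalues of $\Sigma$, and let $E_p$ be the span of the first $p$ eigenvectors. The numbers $x_t=\max\{0,-\log\sigma_t\}$ increase and have sum at most $n(J+C_0)$. Put $p_0=\lceil(\beta+\beta_j)n/2\rceil$. The trace condition gives $\sigma_{p_0}\ge1-(p_0-1)/(\beta_jn)\ge c$.

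Let $p\ge p_0$. By Jensen's inequality, $H(\Sigma)$ is at least $c\sqrt{\sigma_p}$ times the mean of $h$ over the unit sphere of $E_p$. By (2.5), this mean is the average of $\int h_{\Phi B_F}\,ds$ over all $F$ with $F^\perp\subseteq E_p$. The spaces $F^\perp$ and $E_p\cap F$ are uniformly distributed in $E_p$ and have dimension at least $cn$. So Lemma 4.4 gives
$$H(\Sigma)\ge c\sqrt{\sigma_p}\int|P_{E_p}v|\,ds(v).$$

Choose at most $C$ indices $p_0<p_1<\dots$, ending with $n$, with gaps at most $\Delta=\lfloor\delta n\rfloor$. Let $\hat A$ be diagonal in the eigenbasis, with entries $\hat a_t=\sqrt{\sigma_p}$, where $p$ is the first chosen index with $p\ge t$. Summation gives $H(\Sigma)\ge c\int|\hat Av|\,ds$. Moreover, $\hat a_t\ge ce^{-x_{t+\Delta}/2}$ for $t\le n-\Delta$.

By (2.1) and (2.2), $\int|\hat Av|\,ds\ge ce^{-I}(\hat a_1\cdots\hat a_m)^{1/m}$. The first bound follows, since
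$$\frac1m\sum_{t\le m}x_{t+\Delta}\le\frac1{n-\Delta}\sum_tx_t .$$
For the second, take $t=n-\lfloor k/2\rfloor$. As $S\le1/\beta$, we have $\int|\hat Av|\,ds\ge\langle\hat AS\rangle\ge\hat a_t/2$, and $x_{t+\Delta}\le C_0(J+1)$. ∎

We now choose a position. Fix $0<\theta<1/2$. Among all $\Sigma>0$ with $\langle\Sigma\rangle=1$, minimize
$$\alpha_j\log H(\Sigma_2)+\tfrac12J(\Sigma),\qquad\Sigma_2=(1-2\theta^2)\Sigma+2\theta^2 .$$
A minimizer exists, because $H(\Sigma_2)\ge c\theta$. For this minimizer, write $A=\Sigma^{1/2}$, $H=H(\Sigma_2)$ and $J=J(\Sigma)\ge J(\Sigma_2)$. Put
$$x_0=\sqrt{1-2\theta^2}Ag,\qquad x_1=x_0+\theta g_1,\qquad x_2=x_1+\theta g_2,\qquad p(g)=\mathbb E[\nabla h(x_2)\mid g]\in N.$$
Let $W'=\mathbb E\nabla^2h(x_2)\ge0$, where the Hessian is a matrix valued measure. The best affine approximation of $p$ in $L^2$ is $\mathbb Ep+Wg$, with $W=\sqrt{1-2\theta^2}\,W'A$. The Lagrange condition reads
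$$\alpha_j(1-2\theta^2)W'/H+\nu=\Sigma^{-1}.$$
Gaussian integration by parts gives $\langle W'\Sigma_2\rangle=H$ and $\theta^2\langle W'\rangle=\theta\,\mathbb E\,g_2\cdot\nabla h(x_2)\le C\theta$. Multiplying the Lagrange condition by $\Sigma$ and taking traces, we find $0\le\nu-\beta_j\le C\theta/H$. In particular, $\Sigma\le1/\nu\le1/\beta_j$, and $W$ satisfies the matrix hypotheses of Lemma 5.1.

Comparison with the identity matrix shows that the minimum is at most $0$. By Lemma 6.1,
$$J\le C(I+1),\qquad H\ge e^{-C(I+1)}.\tag{6.2}$$
Consequently, if $v_n(N+rB)^{1/n}\ge e^{-\eta}\det(W+rA)^{1/n}$ with $\eta\ge0$, then Lemma 5.1 and (6.1) give
$$U\le-\log H-\frac J{2\alpha}+6\delta I+C\eta+C\theta e^{CI}\Big(1+\log\frac1q\Big).\tag{6.3}$$

**Proposition 6.2.** *We have $U\le(1-c_0+6\delta)I+C\log T$.*

*Proof.* Let $P=N+rB$. In the norm with unit ball $P-P$, the function $p(g)+rAg$ has $L^2$ norm at most $2$. For any norm on $\mathbb R^n$, the projection onto the first Gaussian chaos has norm at most $C\log n$ on vector valued $L^2$, by Pisier's theorem [17, Chapter 2]. Thus $\mathbb E\|(W+rA)\xi\|_{P-P}\le CT$. By (2.3) and the Rogers–Shephard inequality $v_n(P-P)\le4^nv_n(P)$, we may take $\eta=C+\log T$ in (6.3).

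Choose $\theta$ so small that the last term of (6.3) is at most $1$. Since $\alpha/(1-\delta)\le1-\varepsilon/2$, Lemma 6.1 yields
$$U\le\min\{I-c_0J,\ C_0J\}+6\delta I+C\log T .$$
The minimum is at most $C_0I/(C_0+c_0)$. ∎

To remove the term $C\log T$, we show that $p$ is almost affine.

**Lemma 6.3.** *Let $\theta=n^{-1/40}$ and $X=(1-\beta\Sigma_2)/\alpha$. Then $\mathbb E|p-\mathbb Ep-Wg|\le\theta$ and*
$$H\ge\vartheta\int|X^{1/2}v|\,ds(v)+(1-\vartheta)\int|\Sigma_2^{1/2}v|\,ds(v)-\theta .$$

*Proof.* Call a quantity *negligible* if it is $O(n^{-a})$ for every $a$. Let $Z$ be a standard normal variable and $w(z)=e^{\beta z^2/2}\mathbf 1_{|z|\le2T}$. Lemma 4.1 with $t=1-T^{-2}$ and (6.1) give
$$\int w(\sqrt n\,x\cdot v)\,ds(v)\le CT\quad(|x|\le1),\qquad\mathbb Ew(\sqrt\tau Z)\le C\quad(\tau\le1/\beta_j).\tag{6.4}$$

*Step 1: truncation.* With $t=x\cdot v$ and $\rho=|x-tv|$, we have
$$h(x)=\int\rho\hat f(t/\rho)\,ds(v),\qquad\hat f(u)=\sqrt{1+u^2}\,f\big(u/\sqrt{1+u^2}\big),$$
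where the integrand is extended by continuity to $\rho=0$. Let $f^0$ be $\hat f$ times the indicator of $|u|\le T/\sqrt n$, and define $h^0$ accordingly. By (4.2), $|f^0(u)|\le CTw(\sqrt nu)$.

For $0<u<1$, put $a=\beta_j(1-1/n)/(1-u)$. The exponential Markov inequality gives
$$\mathbb P\big((x_2\cdot v)^2>u|x_2|^2\big)\le\det(1+au\Sigma_2)^{-1/2}\big(1-a\,v\cdot\Sigma_2(1+au\Sigma_2)^{-1}v\big)^{-1/2}.$$
Since $\Sigma_2\le1/\beta_j$, concavity shows that the determinant is at least $(1+au/\beta_j)^{\beta_jn}$. So the probability is at most $C\sqrt n(1-u)^{(\beta_jn-1)/2}$. As $\beta_jn\ge k+cn$, it follows from (4.2) that $\mathbb E|h-h^0|(x_2)\le n^Ce^{-cT^2}$. Also $|h-h^0|(x)\le CT^2|x|$ by (6.4). Hence $(h-h^0)(x_2)$ is negligible in $L^2$.

*Step 2: the radial variable.* Let $\varphi$ be the density of $\theta Z/\sqrt n$, and put
$$\Gamma(t,\rho)=\mathbb E\,\rho f^0\Big(\frac{t+\theta Z/\sqrt n}\rho\Big)=\int\rho^2f^0(u)\varphi(\rho u-t)\,du .$$
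For $|t|\le2T/\sqrt n$ and $|\rho-1|\le T^2/\sqrt n$, differentiation under the integral gives
$$|\partial_\rho^d\Gamma(t,\rho)|\le T^C\theta^{-d}w(\sqrt nt),\qquad d=0,1,2 .$$
For $|t|>2T/\sqrt n$ and $\rho\le3/2$, the function $\Gamma$ is negligible.

We have $\mathbb Eh^0(x+\theta g_2)=\int\mathbb E\,\Gamma(x\cdot v,\rho_v)\,ds(v)$, where $\rho_v=|P_{v^\perp}(x+\theta g_2)|$. Put $\Delta(x)=|x|^2+\theta^2-1$, and suppose that $|\Delta(x)|\le T^2/(4\sqrt n)$. If $|x\cdot v|\le2T/\sqrt n$, then $\mathbb E\rho_v^2=1+\Delta(x)+O(T^2/n)$, and $|\rho_v^2-1|\le T^2/\sqrt n$ outside an event of probability $e^{-cT^4}$. The condition on $\Delta$ fails at $x_1$ with probability at most $e^{-cT^4}$. Such events contribute negligibly, because $|f^0|\le e^{CT^2}$.

Let $\tilde h(x)=\mathbb Eh(x+\theta g_2)$. Taylor's formula in $\rho^2$, together with (6.4), now gives
$$\tilde h(x_1)=\Xi_0(x_1)+\Delta(x_1)\Xi_1(x_1)+O(T^C\theta^{-2}/n)\quad\text{in }L^2 .\tag{6.5}$$
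Here $\Xi_d(x)=\int\phi_d(\sqrt n\,x\cdot v)\,ds(v)$, where
$$\phi_d(z)=\mathbf 1_{|z|\le2T}\,(\partial/\partial(\rho^2))^d\,\Gamma(z/\sqrt n,1),\qquad|\phi_d|\le T^C\theta^{-d}w .$$

*Step 3: Hermite expansion.* Let $|\phi|\le w$, and define $\Xi$ from $\phi$ in the same way. Put $\Sigma_1=\Sigma_2-\theta^2$. The Gaussian variables $z_v=\sqrt n\,x_1\cdot v$ have covariances $v\cdot\Sigma_1v'$ and variances in $[\theta^2,1/\beta_j]$. Denote their correlations by $\varkappa(v,v')$.

The normalized Hermite polynomial of degree $l$ is bounded at $y$ by $(C(1+|y|))^l$. By (6.4), the Hermite coefficients of $\phi(z_v)$ therefore satisfy $|c_l(v)|\le C(CT/\theta)^l$. The part of $\Xi(x_1)$ in the chaoses of order at least $d$ has squared norm
$$\iint\sum_{l\ge d}\varkappa(v,v')^lc_l(v)c_l(v')\,ds(v)\,ds(v').$$
By Lemma 4.1, the pairs with $|v\cdot\Sigma_1v'|>T^2/\sqrt n$ have measure at most $e^{-cT^4}$. On them, the sum is bounded by $\|\phi\|_\infty^2\le e^{CT^2}$. For all other pairs, $|\varkappa|\le T^2\theta^{-2}/\sqrt n$. So, for $d=1,3$, the norm in question is at most $T^C\theta^{-2d}n^{-d/4}$.

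Apply this to $\Xi_0$ with $d=3$ and to $\Xi_1$ with $d=1$. By (6.5), there is a polynomial $Q$ of degree at most two with
$$\|(\tilde h-Q)(x_1)\|_{L^2}\le T^C\theta^{-6}n^{-1/4}.$$
Now $p-\nabla Q(x_0)=(n/\theta)\,\mathbb E[(\tilde h-Q)(x_1)g_1\mid g]$. By Bessel's inequality, its $L^2$ norm is at most $T^C\theta^{-7}n^{-1/4}\sqrt n$ times the factor by which the bound on $\|(\tilde h-Q)(x_1)\|_{L^2}$ can be improved. In fact, the three contributions to $\tilde h-Q$ have the following sizes:

- the chaoses of order at least three in $\Xi_0$ contribute $T^C\theta^{-6}n^{-3/4}$;
- the term $\Delta\cdot(\Xi_1-\mathbb E\Xi_1)$ contributes $T^Cn^{-1/2}\cdot\theta^{-3}n^{-1/4}$;
- the remainder in (6.5) contributes $T^C\theta^{-2}/n$.

Thus $\|(\tilde h-Q)(x_1)\|_{L^2}\le T^C\theta^{-6}n^{-3/4}$, and
$$\|p-\nabla Q(x_0)\|_{L^2}\le\frac{\sqrt n}\theta\,T^C\theta^{-6}n^{-3/4}=T^Cn^{-3/40}\le\theta .$$
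Since $\nabla Q(x_0)$ is affine in $g$, the first claim follows.

*Step 4: the mean value.* Put $\mathfrak f(\tau)=\mathbb Ef^0(\sqrt{\tau/n}\,Z)$. Taking expectations in (6.5), we get
$$H=\int\mathfrak f(v\cdot\Sigma_2v)\,ds(v)+O(T^C\theta^{-1}n^{-1/2}).$$
Let $\theta^2\le\tau\le1/\beta_j$, and choose a unit vector $u$ with $|P_{F^\perp}u|^2=\beta\tau$. Then $h_{\Phi B_F}(u)$ is the integral of $f$ against the probability density proportional to $(1-t^2/(\beta\tau))_+^{(k-3)/2}$.

This density is at most $n^C(1-t^2)^{(k-3)/(2\beta\tau)}$. By (4.2), the part of $f$ removed in Step 1 contributes negligibly. On the remaining interval, the density is that of $\sqrt{\tau/n}\,Z$ up to a factor $1+O(T^C\theta^{-4}/n)$. Passing from $f$ to $\hat f$ causes a relative error of the same order. By (6.4),
$$\mathfrak f(\tau)=h_{\Phi B_F}(u)+O(T^C\theta^{-4}/n).$$
Lemma 4.4 now gives $\mathfrak f(\tau)\ge\vartheta\sqrt{(1-\beta\tau)/\alpha}+(1-\vartheta)\sqrt\tau-C/\sqrt n$, which proves the second claim. ∎

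**Proposition 6.4.** *If $n^{-1/50}\le I\le C\log T$, then $U\le(1-c_0+6\delta)I$.*

*Proof.* Take $\theta=n^{-1/40}$. By Proposition 6.2, (6.1) and (6.2), the numbers $q$, $r$ and $H$ are at least $T^{-C}$. Let $P=N-\mathbb Ep+rB$. By (5.1),
$$\|(W+rA)g\|_P\le\max\{1,\ |Ag|+|p-\mathbb Ep-Wg|/r\}.$$
By Lemma 6.3 and (2.3), we may take $\eta=T^C\theta$ in (6.3). Thus
$$U\le-\log H-J/(2\alpha)+6\delta I+T^C\theta .\tag{6.6}$$
We claim that, for $Y=\Sigma_2$ and for $Y=X$,
$$\log\int|Y^{1/2}v|\,ds\ge\max\Big\{-I-(1-c_0)\frac J{2\alpha}-\frac Cn,\ -C_0(J+\sqrt{JI})\Big\}.\tag{6.7}$$

For the first bound we use (2.1). If $Y=\Sigma_2$, then $v_m(Y^{1/2}B)^{1/m}\ge v_n(Y^{1/2}B)^{1/n}\ge e^{-J/2}$. If $Y=X$, then $c\le X\le C$ by (6.1). Corollary 5.3 and (5.2) give $\frac1m\log v_m(X^{1/2}B)\ge-\sqrt\beta J/(2\alpha)-C/n$.

For the second bound, note that $\langle Y\rangle=1$ and $|Y^{1/2}-1|^2\le|Y-1|^2\le C_0J$. By Corollary 3.2,
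$$\int|Y^{1/2}v|\,ds\ge\langle Y^{1/2}S\rangle\ge1-C_0J-C_0\sqrt{J\min\{I,1\}} .$$
This suffices when $J\le c_0$. Otherwise, use $\int|Y^{1/2}v|\,ds\ge c_0\langle YS\rangle$. Since $0\le S\le1/\beta$, the number $\langle YS\rangle$ is at least the average of the $k$ smallest eigenvalues of $\Sigma_2$ if $Y=\Sigma_2$, and of the $i$ smallest if $Y=X$. Both averages are at least $e^{-C_0(J+1)}$. This proves (6.7).

Lemma 6.3, (6.6) and (6.7) give
$$U\le\min\{I-c_0J,\ C_0(J+\sqrt{JI})\}+6\delta I+T^C\theta .$$
If $J/I$ is below a small constant depending on $\varepsilon$, the second entry is at most $I/2$. Otherwise the first is at most $(1-c_0)I$. Finally, $T^C\theta=o(I)$. ∎

## 7. Bodies with small deficit

For small $I$, all errors have to be $o(I)$. Here Corollary 4.3 replaces Lemma 6.3. For Gaussian hypercontractivity and Hermite expansions we refer to [10].

**Lemma 7.1.** *Let $0<I\le n^{-1/50}$ and $X=1+\gamma(S-1)$. Let $\Sigma=A^2$ satisfy $c\le\Sigma\le C$, $\langle\Sigma\rangle=1$ and $|\Sigma-1|^2\le CI$. Put $\lambda=\langle X\Sigma\rangle$ and $x=A\xi$. Then, for some vector $b$,*
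$$\mathbb E|\nabla h(x)-b-Xx/\sqrt\lambda|^2+|\mathbb Eh(x)-\sqrt\lambda|\le Cn^{-1/200}I .$$

*Proof.* Let $Y_l$ be the homogeneous harmonic polynomial which extends $\pi_lh$, and put $h_l(x)=|x|^{1-l}Y_l(x)$. We have $c\le|x|\le C$, $\mathbb E(|x|^2-1)^2\le CI/n$, and $\lambda=1+\langle(X-1)(\Sigma-1)\rangle=1+O(I)$.

*Degrees $l\le2$.* By Corollary 3.2,
$$h_0(x)+h_2(x)=\frac12\Big(|x|+\frac{x\cdot Xx}{|x|}\Big)+\frac{x\cdot(X-1)x}{2(n+1)|x|},\qquad h_1=0 .$$
The variance of $x\cdot Xx$ is $O(I/n)$. So the mean of this function is $\frac12(1+\lambda)+O(I/n)=\sqrt\lambda+O(I^2+I/n)$. Its gradient differs from $Xx/\sqrt\lambda$ by $O(I^2+I/n)$ in mean square.

*Degrees $3\le l\le\delta_1n$.* We first show that a homogeneous harmonic polynomial $Y$ of degree $1\le d\le n$ satisfies
$$\mathbb EY(x)^2\le C^d\Big(1+\frac{nI}d\Big)^{d/2}\|Y\|_2^2,\qquad|\mathbb EY(x)|\le C^d\Big(1+\frac{nI}d\Big)^{d/4}\min\{1,\sqrt{nI}\}\|Y\|_2 .\tag{7.1}$$
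Let $\rho_l$ be the Hermite components of the Gaussian measure with covariance $\Sigma$, relative to the standard one. For small $t>0$,
$$\sum_lt^l\|\rho_l\|^2=\det(1-t^2(\Sigma-1)^2)^{-1/2}.$$
For $t^2=c/(1+nI/d)$, the right side is at most $1+C^d\min\{1,nI\}$. Pair this expansion with $Y$ and with $Y^2$. By hypercontractivity, the Gaussian $L^2$ norm of $Y^2$ is at most $3^d$ times the square of that of $Y$. Polar coordinates then give (7.1).

Put $\eta_l=I+l/n$ and $b_l=\mathbb E\nabla Y_l(x)$. The derivatives of $Y_l$ are harmonic, with $\|\nabla Y_l\|_2^2\le Cnl\|Y_l\|_2^2$ and $\|\nabla^2Y_l\|_2^2\le Cn^2l^2\|Y_l\|_2^2$. By Poincaré's inequality on the sphere, $\mathbb E|\nabla Y_l(x)-b_l|^2$ is at most $C/n$ times the mean of the squared Hilbert–Schmidt norm of $\nabla^2Y_l(x)$. Hence (7.1) and Corollary 4.3 give
$$\mathbb EY_l(x)^2+|b_l|^2/n\le C^l\eta_l^{l/2}I,\qquad\mathbb E|\nabla Y_l(x)-b_l|^2\le C^l\eta_l^{(l-2)/2}I .$$
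Next, we have
$$\nabla h_l=|x|^{1-l}\nabla Y_l-(l-1)|x|^{-1-l}Y_l\,x,\qquad\mathbb E(|x|^{1-l}-1)^2\le C^lI/n,$$
and $\eta_l\min\{1,nI\}\le(l+1)I$. It follows that
$$\mathbb E|\nabla h_l(x)-b_l|^2\le C^l\eta_l^{(l-2)/2}I,\qquad|\mathbb Eh_l(x)|\le C^l\eta_l^{(l-2)/4}I .$$
If $\delta_1$ is a small enough constant, then $\sum_{3\le l\le\delta_1n}C^l\eta_l^{(l-2)/4}\le C\eta_3^{1/4}\le Cn^{-1/200}$. These degrees therefore obey the required bounds, with $b=\sum b_l$.

*Degrees $l>\delta_1n$.* Let $\psi=h-\sum_{l\le\delta_1n}h_l$. By Corollary 4.3, $\|\nabla\psi\|_2^2\le e^{-cn}I$. The direction of $x$ has the density $\rho(u)=(\det\Sigma)^{-1/2}(u\cdot\Sigma^{-1}u)^{-n/2}$.

If $I\le n^{-3}$, then $\rho$ and $|x|$ are uniformly $1+O(n^{3/2}\sqrt I)$. Since $\mathbb E\psi(\xi)=0$, both $\mathbb E|\nabla\psi(x)|^2$ and $|\mathbb E\psi(x)|$ are at most $e^{-cn}I$.

Suppose that $I>n^{-3}$. Let $a$ be a large constant and $a'$ its conjugate exponent. A direct computation shows that the ratio of the Gaussian densities with covariances $\Sigma$ and $1$ has $L^{a'}$ norm at most $e^{CnI}$. The same holds for its conditional expectation $\rho$. By Hölder's inequality,
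$$\mathbb E|\nabla\psi(x)|^2\le e^{CnI}\|\nabla\psi\|_{2a}^2 .$$
Hypercontractivity on the sphere [13], the bound $|\nabla h|\le C$ and Corollary 4.3 give, for small $\delta_1$,
$$\|\nabla\psi\|_{4a}\le C+\sum_{l\le\delta_1n}C^l\|\nabla h_l\|_2\le C\sqrt n .$$
Interpolating with the $L^2$ bound, and using $I=o(1)$, we get $\mathbb E|\nabla\psi(x)|^2\le e^{-cn}$. Since $|\psi(x)|\le|x||\nabla\psi(x)|$, both errors are again at most $e^{-cn}I$. ∎

**Proposition 7.2.** *If $\delta$ is small enough in terms of $\varepsilon$, and $I\le n^{-1/50}$, then $U\le(1-c_0+6\delta)I$.*

*Proof.* If $I=0$, then $K$ and $N$ are balls. So let $I>0$, and put $X=1+\gamma(S-1)\ge0$.

Consider $\Sigma=(\beta_j+\alpha_jX/\lambda)^{-1}$ as a function of $\lambda$. At $\lambda=1$ we have $\langle\Sigma\rangle=1+O(I)$, and near this point the derivative of $\langle\Sigma\rangle$ is at least $c$. Hence $\langle\Sigma\rangle=1$ for some $\lambda=1+O(I)$. The resulting $\Sigma$ satisfies the hypotheses of Lemma 7.1, and $\Sigma\le1/\beta$.

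By Proposition 6.2, $q\ge T^{-C}$. Apply Lemma 5.2 to $p(\xi)=\nabla h(A\xi)$, noting that $p(\xi)\cdot A\xi=h(A\xi)$. With (6.1) we obtain
$$U\le-\tfrac12\gamma(\langle S\Sigma\rangle-1)-\frac{J(\Sigma)}{2\alpha}+(6\delta+o(1))I .\tag{7.2}$$

Put $S'=(1-\delta)S+\delta$ and $X'=(S'^{-1}-\beta_m)/\alpha_m$. Then $c\le X'\le C$ and $|X'-1|^2\le CI$. By concavity, $\langle SS'^{-1}\rangle\le1$, and so $\int|X'^{1/2}v|\,ds\le\langle X'S\rangle^{1/2}\le1$. In Corollary 5.3, the matrix associated with $X'$ is $S'$, and $\langle X'S'\rangle=1$. Thus (2.1) yields
$$J(S')/(2\alpha)\le(1+o(1))I .$$
Let $c_0$ be the constant of (5.3), and assume that $\delta\le c_0/2$. Then
$$\gamma(\langle S\Sigma\rangle-1)=\frac{\gamma(\langle S'\Sigma\rangle-1)}{1-\delta}\ge-\Big(1-\frac{c_0}2\Big)\frac{J(\Sigma)+J(S')}\alpha .$$
Insert the last two estimates into (7.2). ∎

## 8. Proof of Theorems 1 and 2

*Proof of Theorem 2.* Suppose first that $f$ is smooth and $I(\Phi K)\le3I(K)$. By homogeneity we may assume that $v_i(K)=1$. The constants $c_0$ in Propositions 6.2, 6.4 and 7.2 do not depend on $\delta$. We fix $\delta$ so small that Proposition 7.2 applies and $12\delta$ is less than each of them.

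Proposition 6.2 gives the assertion if $I(K)\ge C\log\log n$, for a large constant $C$. Propositions 6.4 and 7.2 cover all smaller deficits.

For general $\Phi$, we may assume that $I(K)>0$. Approximate $\Phi$ by valuations $\Phi^{(t)}$ with smooth generating functions. If $I(\Phi K)\le2I(K)$, then eventually $I(\Phi^{(t)}K)\le3I(K)$. All constants are uniform in the valuation, so the inequality passes to the limit. ∎

*Proof of Theorem 1.* Let $\dim K\ge m$ and $0<\eta<1$, and put $K_t=\Phi_\eta^tK$ for $t=0,1,\dots$ By (2.7), the sequence $I(K_t)$ is bounded. So $I(K_{t+1})\le2I(K_t)$ for some $t$. By (2.6) and Theorem 2,
$$G_{\Phi_\eta}(K)\le G_{\Phi_\eta}(K_t)\le-c_0I(K_t)\le0 .$$
Letting $\eta\to0$, we obtain $v_m(\Phi K)\ge v_m(K)^i$. This is the desired inequality, and it shows that all iterates $\Phi^tK$ have dimension at least $m$.

Balls give equality. Conversely, suppose that $G_\Phi(K)=0$. By (2.6) and the inequality just proved, $G_\Phi(\Phi K)=0$. Hence $\Phi^2K$ is homothetic to $K$, and $I(\Phi^2K)=I(K)$.

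If $I(\Phi K)\le I(K)$, then Theorem 2 gives $0=G_\Phi(K)\le-c_0I(K)$, so $K$ is a ball. If $I(\Phi K)>I(K)$, then Theorem 2 applies to $\Phi K$ and gives $I(\Phi K)=0$, which is impossible. ∎
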